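\documentclass[11pt,twoside]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\e}{\varepsilon}
\newcommand{\bz}{\mathbf z}

\begin{document}
\title{\bf Solutions with a prescribed singular point for conformal $Q$-curvature equations on $\Sn$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $0<\sigma<n/2$ and let $K$ be a positive H\"older continuous function on $\Sn$. We prove that the equation
$$P_\sigma v=Kv^{\frac{n+2\sigma}{n-2\sigma}}\qquad\text{on }\Sn$$
has a positive solution with exactly one singular point if and only if $K$ is not constant. Moreover, the singular point can be prescribed. It can be any minimum point of $K$, however degenerate. If $K$ is a Morse function and $n\ge3$, it can be any point other than a local maximum. If $K\in C^2$ and $n-2\sigma<2$, it can be any point other than a global maximum, and this is sharp. The corresponding metrics are complete. On $\R^n$ we obtain slowly decaying entire solutions whenever $K$ is nonconstant and approaches a positive limit from above at some power rate. This is a nonradial counterpart of a theorem of Ding and Ni.
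\end{abstract}

\section{Introduction}

Let $n\ge2$ and $0<\sigma<n/2$, and put
$$\gamma=\frac{n-2\sigma}{2},\qquad p=\frac{n+2\sigma}{n-2\sigma}.$$
We consider the conformal $Q$-curvature equation
\begin{equation}\label{sphere}
P_\sigma v=Kv^p\qquad\text{on }\Sn,
\end{equation}
where
$$P_\sigma=\frac{\Gamma(B+\frac12+\sigma)}{\Gamma(B+\frac12-\sigma)},\qquad B=\sqrt{-\Delta_{g_{\Sn}}+\Big(\frac{n-1}2\Big)^2}.$$
The equation prescribes the $Q$-curvature of order $2\sigma$ of the metric $v^{2/\gamma}g_{\Sn}$. The inverse of $P_\sigma$ is the integral operator with kernel $c_{n,\sigma}|\xi-\eta|^{-2\gamma}$, where $c_{n,\sigma}|x|^{-2\gamma}$ is the fundamental solution of $(-\Delta)^\sigma$; see \cite{JLX}.

We call $v$ a \emph{solution with singular point $\xi_0$} if $v\in L^p(\Sn)$ solves \eqref{sphere} in the sense of distributions, is positive and continuous on $\Sn\setminus\{\xi_0\}$, and is unbounded near $\xi_0$. This paper concerns two questions. Which functions $K$ admit such a solution? For a given $K$, which points $\xi_0$ can occur?

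For $\sigma=1$, finding regular solutions of \eqref{sphere} is the Nirenberg problem, which is subject to the obstruction of Kazdan and Warner \cite{KW}. For constant $K$, Caffarelli, Gidas and Spruck \cite{CGS} excluded solutions with one singular point, while any finite set of at least two points is a singular set by Schoen \cite{S} and Mazzeo and Pacard \cite{MP}. Taliaferro \cite{T} found, for $n\ge6$, a $C^1$-dense set of positive functions $K$ that admit a solution with one singular point. His solutions can be arbitrarily large near that point. Conditions on $K$ that rule out such growth are given in \cite{CL,Lin00,TZ}.

For higher and fractional orders, the nonexistence result for constant $K$ is due to Lin \cite{Lin98}, Wei and Xu \cite{WX}, Chen, Li and Ou \cite{CLO} and Li \cite{Li}. Du and Yang \cite{DY} extended Taliaferro's theorem to integers $\sigma=m$ and $n\ge2m+4$. Du, Yang and Yang \cite{DYY} recently treated $n=2m+3$. In all of these constructions $K$ is produced together with the solution, so they do not decide whether a given $K$ admits one.

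Our first theorem answers the first question.

\begin{theorem}\label{T1}
Let $K$ be a positive H\"older continuous function on $\Sn$. Then \eqref{sphere} has a solution with one singular point if and only if $K$ is not constant. In that case, for every minimum point $\xi_0$ of $K$, there are infinitely many solutions with singular point $\xi_0$ that satisfy
\begin{equation}\label{rate}
C^{-1}|\xi-\xi_0|^{-\gamma}\le v(\xi)\le C|\xi-\xi_0|^{-\gamma}
\end{equation}
with a constant $C$ depending on $v$.
\end{theorem}

By \eqref{rate}, the metric $v^{2/\gamma}g_{\Sn}$ is complete on $\Sn\setminus\{\xi_0\}$. The next theorem treats the other points of the sphere. It allows $K$ to change sign.

\begin{theorem}\label{T2}
Let $K\in C^1(\Sn)$ and $K(\xi_0)>0$. Then \eqref{sphere} has infinitely many solutions with singular point $\xi_0$ satisfying \eqref{rate} in each of the following cases:
\begin{itemize}
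\item[(i)] $\nabla K(\xi_0)\ne0$;
\item[(ii)] $n\ge3$, $K\in C^2(\Sn)$, and $\nabla^2K(\xi_0)$ has a positive eigenvalue;
\item[(iii)] $n-2\sigma<2$, $K\in C^2(\Sn)$, and $K(\xi_0)<\max_{\Sn}K$.
\end{itemize}
\end{theorem}

Thus, for a positive Morse function and $n\ge3$, every point other than a local maximum occurs. Case (iii) covers the scalar curvature equation on $\mathbb S^3$ and the equation of order $2m$ on $\mathbb S^{2m+1}$, with no nondegeneracy assumption.

\begin{remark}
Maximum points have to be excluded. For $K=2+\xi_{n+1}$, the Liouville theorem of Xu and Yang \cite[Theorem 1.1]{XY} shows that there is no positive solution which is continuous away from the north pole. For this $K$ there is therefore no regular solution, and the possible singular points are exactly the points other than the north pole.
\end{remark}

\begin{remark}
Our solutions are not large in the sense of \cite{T,DY}. In general they cannot be: for integer $\sigma$ and positive $K\in C^1$, the upper bound in \eqref{rate} holds whenever $\nabla K(\xi_0)\neq0$, by Jin and Yang \cite{JY}. We do not know whether Theorem \ref{T1} holds for all continuous $K$, or whether (iii) holds for $n-2\sigma\ge2$.
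\end{remark}

To prove these theorems, take $\xi_0$ to be the north pole and let
$$F(x)=\Big(\frac{2x}{1+|x|^2},\frac{|x|^2-1}{|x|^2+1}\Big),\qquad u(x)=\Big(\frac2{1+|x|^2}\Big)^\gamma v(F(x)).$$
Writing $K$ for $K\circ F$, we see that \eqref{sphere} is equivalent to
\begin{equation}\label{flat}
u(x)=c_{n,\sigma}\int_{\R^n}\frac{K(y)u(y)^p}{|x-y|^{n-2\sigma}}\,dy,
\end{equation}
the integral form of $(-\Delta)^\sigma u=Ku^p$ in $\R^n$. The estimate \eqref{rate} becomes
\begin{equation}\label{slow}
C^{-1}(1+|x|)^{-\gamma}\le u(x)\le C(1+|x|)^{-\gamma}.
\end{equation}
We prove the following result on $\R^n$.

\begin{theorem}\label{T3}
Let $K=K_\infty+\kappa$, where $K_\infty>0$ is a constant and $\kappa\in L^q(\R^n)\cap L^\infty(\R^n)$ for some $1\le q<\infty$. Assume one of the following.
\begin{itemize}
\item[(a)] $\int_{\R^n}\kappa_-<\int_{\R^n}\kappa_+\le\infty$.
\item[(b)] For some $\beta\in(0,n)$ and $c>0$, we have $|\kappa|\le C|x|^{-\beta}$ in $\R^n$, and $\kappa\ge c|x|^{-\beta}$ for large $x$ in a nonempty open cone.
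\item[(c)] There are $k>K_\infty$, $x_0\in\R^n$ and $\beta,\beta'\in(0,n)$ with $\frac1\beta+\frac1{\beta'}<\frac2{n-2\sigma}$ such that
$$|\kappa(x)|\le C|x|^{-\beta},\qquad 0\le k-K(x)\le C|x-x_0|^{\beta'}\qquad\text{in }\R^n.$$
\end{itemize}
Then \eqref{flat} has infinitely many continuous solutions satisfying \eqref{slow}.
\end{theorem}

If $\sigma=m$ is an integer and $K$ is positive and locally H\"older continuous, these solutions are of class $C^{2m}$, and \eqref{flat} gives $(-\Delta)^su>0$ for $1\le s<m$.

Theorems \ref{T1} and \ref{T2} follow from Theorem \ref{T3} with $K_\infty=K(\xi_0)$. At a minimum point of a nonconstant $K\in C^\alpha(\Sn)$ we have $0\le\kappa\le C(1+|x|)^{-\alpha}$ and $\kappa\not\equiv0$, so (a) holds. For constant $K$, every positive continuous solution of \eqref{flat} is a multiple of $(\lambda^2+|x-a|^2)^{-\gamma}$ by \cite{CLO,Li}, so $v$ is bounded. Taylor's formula in the chart $x/|x|^2$ gives (b) with $\beta=1$ in case (i). If $\nabla K(\xi_0)=0$, it gives (b) with $\beta=2$ in case (ii), and (c) with $\beta=\beta'\in(n-2\sigma,2)$ in case (iii).

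The existence problem on $\R^n$ goes back to Ni \cite{Ni}. For $\sigma=1$ and radial nonincreasing $K$, Ding and Ni \cite{DN} obtained slowly decaying solutions by ODE methods. In the other direction, there is no positive solution if $K\in C^1$ is positive, nonconstant and nondecreasing along rays, with a limit at infinity. This was proved by Lin \cite{Lin98b} for $\sigma=1$, and by Xu and Yang \cite[Theorem 1.2]{XY} for $\sigma<1$ and for integer $\sigma$. Case (a) gives existence on the opposite side, without symmetry or monotonicity.

We prove Theorem \ref{T3} in the next section. The solution is close to an infinite sum of bubbles whose scales grow geometrically. Such towers appear, for constant $K$, in \cite{S} and in the constructions of Ao, DelaTorre, Gonz\'alez and Wei \cite{ADGW} and Andrade, Wei and Ye \cite{AWY}. As in \cite{ADGW}, the scales are determined by a Toda type system. The effect of $K$ on a bubble is measured by a Poisson integral $\bar K$ of $K$, as in the perturbation results \cite{CY,AGP}.

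Every bubble except the first is held in place by its two neighbours. The first has only one neighbour, whose pull must be balanced by $K$. Since $K$ may be completely degenerate, we can use neither the implicit function theorem nor a degree for this balance. Instead we show that the force on the first bubble is the gradient of a renormalized energy. For a fixed spacing of the tower, one would have to find a saddle point of this energy. We let the spacing depend on the scale of the first bubble, which turns the problem into a maximization. A $C^0$ estimate of the energy then suffices.

\section{Proof of Theorem \ref{T3}}

The proof is divided into seven steps.

\medskip
\noindent{\it Step 0. Preliminaries.} Note that $\gamma(p+1)=n$. For $z=(a,t)\in\R^n\times\R$ and $\lambda=e^t$, let
$$U_z(x)=\Big(\frac\lambda{\lambda^2+|x-a|^2}\Big)^\gamma,\qquad d\mu_z=U_z^{p+1}dx,\qquad U=U_{(0,0)}.$$
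The total mass $m_0$ of $\mu_z$ does not depend on $z$. After multiplying $K$ and $u$ by constants, we may assume that $K_\infty=1$ and that the equation is
\begin{equation}\label{eq}
u=I(Ku^p),
\end{equation}
where $I$ is the multiple of the Riesz potential for which $I(U_z^p)=U_z$.

Let $D=(\lambda\nabla_a,\partial_t)$. We call its first $n$ components horizontal and its last component vertical. For all $s\ge1$ and $r\in\R$,
\begin{equation}\label{harnack}
|D^sU_z^r|\le C(s,r)U_z^r.
\end{equation}
In particular, moving $z$ for a bounded time along a component of $D$ changes $U_z$ by a bounded factor. Put
$$\zeta_z=DU_z/U_z,\qquad A_zh=U_z^{-1}I(U_z^ph).$$
Under the map $x\mapsto F((x-a)/\lambda)$, the measure $\mu_z$ becomes a fixed multiple of surface measure, $\zeta_z$ becomes $\gamma\xi$, and $A_z$ becomes $P_\sigma(1)P_\sigma^{-1}$. Hence $\int\zeta_z\,d\mu_z=0$ and $\int\zeta_z\otimes\zeta_z\,d\mu_z=m_1\mathrm{Id}$ with $m_1>0$. The operator $A_z$ is symmetric with respect to $\mu_z$, and compact on $L^\infty$ and on $L^1(\mu_z)$. Its eigenvalue on spherical harmonics decreases strictly with the degree, and
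$$A_z1=1,\qquad A_z\zeta_z=\zeta_z/p.$$
By the Fredholm alternative,
$$\mathcal L_z(\psi,c)=\Big(\psi-A_z(p\psi+c\cdot\zeta_z),\ \int\psi\zeta_z\,d\mu_z\Big)$$
is an isomorphism of $L^\infty\times\R^{n+1}$ and of $L^1(\mu_z)\times\R^{n+1}$, with bounds independent of $z$. Indeed, for an element of the kernel, testing with $\zeta_z$ gives $c=0$. Then $\psi$ is a combination of the components of $\zeta_z$ that is orthogonal to all of them.

H\"older's inequality on the sphere gives, with $\eta=\sigma/n$,
\begin{equation}\label{holder}
\|A_zh\|_\infty\le C\|h\|_\infty^{1-\eta}\Big(\int|h|\,d\mu_z\Big)^\eta.
\end{equation}
We shall also use the interpolation inequality for functions on $[-1,1]$:
\begin{equation}\label{interp}
|h|\le M_0,\quad |h^{(s)}|\le M_s,\quad M_0\le M_s\quad\Longrightarrow\quad|h'(0)|\le C(s)M_0^{1-1/s}M_s^{1/s}.
\end{equation}

\medskip
\noindent{\it Step 1. Selecting a region for the first bubble.} Let $\bar K(z)=\int K\,d\mu_z$. In cases (a) and (b) put $k=1$. In case (c), $k>1$ is the given constant.

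\begin{lemma}\label{select}
There are constants $\Lambda\ge1$ and $\nu_0\in(0,1/2]$ with the following property. There exist arbitrarily small $\e>0$, each with a point $z_*=(a_*,t_*)$, such that the number $L=\gamma^{-1}\log(1/\e)$ and the set
$$S=\{z=(a,t):\ |t-t_*|\le1,\ \bar K(z)\ge\bar K(z_*)-\e/\Lambda\}$$
satisfy:
\begin{itemize}
\item[(H1)] $S$ is compact and does not meet $\{t=t_*+1\}$;
\item[(H2)] $\int|K-k|\,d\mu_z\le\Lambda\e$ for $z\in S$;
\item[(H3)] $\int|\kappa|\,d\mu_{(a,t)}\le\Lambda\e e^{-\nu_0(t-t_*)}$ for all $a\in\R^n$ and $t\ge t_*+(1-\nu_0)L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let
$$m(t)=\sup_a\int\kappa\,d\mu_{(a,t)},\qquad m^*(t)=\sup_a\int|\kappa|\,d\mu_{(a,t)}.$$
These functions are continuous by \eqref{harnack}. Since $\kappa\in L^q\cap L^\infty$, we have $m^*(t)\le Ce^{-nt/q}$, and $\int|\kappa|\,d\mu_{(a,t)}\to0$ as $|a|\to\infty$, locally uniformly in $t$. If $|\kappa|\le C|x|^{-\beta}$ with $\beta<n$, then $m^*(t)\le Ce^{-\beta t}$ by scaling.

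We claim that in cases (a) and (b)
\begin{equation}\label{compare}
0<m^*(t)\le Cm(t)\qquad\text{for large }t.
\end{equation}
In case (a), monotone convergence gives $e^{nt}\int\kappa\,d\mu_{(0,t)}\to\int\kappa\in(0,\infty]$. Also $m^*(t)\le m(t)+2e^{-nt}\int\kappa_-$, and \eqref{compare} follows.

In case (b), let $Q=c|x|^{-\beta}$ in the cone and $Q=-C|x|^{-\beta}$ elsewhere. Then $(\kappa-Q)_-\in L^1$. For a point $a_0\neq0$ of the cone and $s$ sufficiently negative, $\int Q\,d\mu_{(a_0,s)}>0$. By homogeneity, $m(t)\ge c'e^{-\beta t}-Ce^{-nt}$ with $c'>0$. This proves \eqref{compare}.

In these two cases take $\nu_0=\min\{1/2,n/(2q)\}$. Given a large $t_0$, let $t_*$ maximize $m(t)e^{\nu_0t}$ on $[t_0,\infty)$; this is the device of P\'olya peaks. Put $\e=m(t_*)$, and choose $a_*$ at which this supremum is attained. Then $\e\to0$ as $t_0\to\infty$, and
$$m(t)\le\e e^{-\nu_0(t-t_*)}\qquad\text{for }t\ge t_*.$$
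On $S$ we have $\int\kappa\,d\mu_z\ge(1-1/\Lambda)\e$, so (H1) holds for large $\Lambda$. Properties (H2) and (H3) follow from \eqref{compare} and \eqref{harnack}.

In case (c), let $\varrho(t)=\inf_a\int(k-K)\,d\mu_{(a,t)}$. Taking $a=x_0$ shows that $\varrho(t)\le Ce^{\beta't}$. The integral tends to $(k-1)m_0$ as $|a|\to\infty$. So for very negative $t$ the infimum is attained and positive. Given a very negative $t_0$, let $t_*+1$ maximize $\varrho(t)e^{-\beta't/2}$ on $(-\infty,t_0]$. Put $\e=\varrho(t_*+1)$, and let $a_*$ attain $\varrho(t_*)$. For large $\Lambda$,
$$\int(k-K)\,d\mu_z\le(e^{-\beta'/2}+1/\Lambda)\e<\e\qquad\text{on }S,$$
which gives (H1) and (H2).

Since $\frac1\beta+\frac1{\beta'}<\frac1\gamma$, we can choose $\nu_0$ so small that $(\beta-\nu_0)(1-\nu_0)/\gamma\ge1+\beta/\beta'$. As $\e\le Ce^{\beta't_*}$, we get for $t\ge t_*+(1-\nu_0)L$
$$m^*(t)\le Ce^{-\beta t}\le C\e^{-\beta/\beta'}e^{-(\beta-\nu_0)(1-\nu_0)L}e^{-\nu_0(t-t_*)}\le C\e e^{-\nu_0(t-t_*)}.$$
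This is (H3).
\end{proof}

From now on $\e$ is one of these numbers and is sufficiently small.

\medskip
\noindent{\it Step 2. Solving the equation up to multipliers.} Put $k_1=k$, $k_j=1$ for $j\ge2$, and $b_j=k_j^{-1/(p-1)}$. For points $z_j=(a_j,t_j)$ we write $\lambda_j,U_j,\mu_j,\zeta_j,A_j,\mathcal L_j$ for the objects of Step 0, and $D_j$ for $D$ acting on $z_j$.

Fix $M\ge1$. We call $\bz=(z_1,\dots,z_N)$ a \emph{chain} if, for some $a\in\R^n$ and all $j$,
\begin{equation}\label{chain}
|a_j-a|\le M\lambda_j,\quad|t_{j+1}-t_j-L|\le M,\quad\int|K-k_j|\,d\mu_j\le M\e^{1+\nu_0(j-1)/(2\gamma)}.
\end{equation}
By \eqref{harnack}, moving one $z_j$ for time at most one along a component of $D_j$ gives again a chain, with a larger $M$. Steps 2 and 3 also apply to the \emph{constant problem}, in which $K$ and all $k_j$ are replaced by $1$.

The constants $C$ below may depend on $n,\sigma,K,M$, but not on $\e$, $N$ or the chain. The letter $\nu$ denotes a positive exponent, depending only on $n,\sigma,\nu_0$, which may decrease from line to line.

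Let $V=\sum_jU_j$. By \eqref{chain}, up to bounded factors,
\begin{equation}\label{cyl}
|x-a|^\gamma U_j(x)\sim\exp\big(-\gamma\big|\log|x-a|-t_j\big|\big).
\end{equation}
Hence $V\le C\max_jU_j$, and the functions $\pi_j=U_j/(\sum_iU_i^p)^{1/p}$ satisfy $1\le\sum_j\pi_j\le C$.

Fix $0<\theta<\min\{1,(p-1)/2\}$, so that $2\gamma(1+\theta)<n<2\gamma(p-\theta)$. In the integral $\int U_i^{1+\theta}U_j^{p-\theta}$, use $U_i\le\lambda_i^{-\gamma}$ if $i>j$, and $U_i\le\lambda_i^\gamma|x-a_i|^{-2\gamma}$ if $i<j$. With $w_j=(V-U_j)/U_j$ we obtain
\begin{equation}\label{inter}
\|U_i/U_j\|_{L^{1+\theta}(\mu_j)}\le(C\e)^{|i-j|}\quad(i\ne j),\qquad\|w_j\|_{L^{1+\theta}(\mu_j)}\le C\e.
\end{equation}

Our unknown is $X=(X_j)$, where $X_j=(\varphi_j,c_j)\in L^\infty\times\R^{n+1}$, with the norm $\|X\|=\max_j\|X_j\|$. Set
$$u=\sum_jU_j\varphi_j,\qquad\Theta=\frac{u^p}{\sum_jU_j^p}=\Big(\sum_j\pi_j\varphi_j\Big)^p.$$
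We solve the system
\begin{equation}\label{system}
\mathcal H_j(\bz,X):=\Big(\varphi_j-A_j(K\Theta+c_j\cdot\zeta_j),\ \int uU_j^p\zeta_j\,dx\Big)=0,\qquad1\le j\le N.
\end{equation}
Multiplying the first components by $U_j$ and summing gives
\begin{equation}\label{proj}
u=I\Big(Ku^p+\sum_jU_j^p\,c_j\cdot\zeta_j\Big).
\end{equation}

We shall compare a chain with its subchains. If $J\subset\{2,\dots,N\}$ is an interval, primes denote the objects of the constant problem for $(z_j)_{j\in J}$. For $j\in J$, we write $d_j$ for the distance from $j$ to $\{1,\dots,N\}\setminus J$.

\begin{lemma}\label{solve}
Let $X^0_j=(b_j,0)$. There is a constant $\rho>0$ such that \eqref{system} has a unique solution with $\|X-X^0\|\le\rho$. It is smooth in $\bz$, and its derivatives of each order with respect to the $D_i$ are bounded uniformly. Moreover,
$$\|X-X^0\|\le C\e^\nu,\qquad\|D_iX_j\|\le C\e^{\nu|i-j|},\qquad\|X_j-X_j'\|\le C\e^{\nu d_j}.$$
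\end{lemma}

\begin{proof}
For small $\rho$, the function $\sum_j\pi_j\varphi_j$ lies between two positive constants on the ball $\|X-X^0\|\le\rho$. By \eqref{harnack}, the derivatives of $\mathcal H$ of each order are bounded there, as multilinear maps for the maximum norms.

Let $\partial_i$ denote $D_i$ or the derivative in $X_i$. Then $|\partial_i\Theta|\le C\pi_i\le C\min\{1,U_i/U_j\}$. So \eqref{holder} and \eqref{inter} give
\begin{equation}\label{offdiag}
\|\partial_i\mathcal H_j\|\le C\e^{2\nu|i-j|}.
\end{equation}
Considering the sets $\{w_j\le1\}$ and $\{w_j>1\}$ separately, we also find
$$|\Theta-\varphi_j^p|+|\partial_{\varphi_j}\Theta-p\varphi_j^{p-1}|\le C\min\{1,w_j\}.$$
Since $k_jb_j^{p-1}=1$, it follows from \eqref{holder}, \eqref{chain} and \eqref{inter} that
$$\|\mathcal H_j(\bz,X^0)\|\le C\e^\nu,\qquad\|\partial_{X_j}\mathcal H_j-\mathcal L_j\|\le C(\rho+\e^\nu).$$

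Consequently $\partial_X\mathcal H$ differs from $\mathrm{diag}(\mathcal L_j)$ by an operator of norm at most $C(\rho+\e^\nu)$. By \eqref{offdiag}, this holds for every weighted norm $\|X\|_\omega=\max_j\|X_j\|/\omega_j$ with $\omega_{j\pm1}\le\e^{-\nu}\omega_j$. We fix $\rho$ small. The contraction principle, with $\omega\equiv1$, gives existence, uniqueness and the first estimate. In addition,
\begin{equation}\label{stab}
\|(\partial_X\mathcal H)^{-1}\|_\omega\le C,\qquad\|\tilde X-X\|_\omega\le C\|\mathcal H(\bz,\tilde X)\|_\omega
\end{equation}
for every $\tilde X$ in the ball. Differentiating \eqref{system} repeatedly gives the bounds on all derivatives of $X$. Differentiating once and taking $\omega_j=\e^{\nu|i-j|}$ gives the second estimate.

For the third estimate, insert $(X_j)_{j\in J}$ into the constant problem for the subchain. This changes $K\Theta$ by at most $C(|\kappa|+\sum_{l\notin J}\pi_l)$, and it changes $u$ by at most $C\sum_{l\notin J}U_l$. Since $d_j\le j-1$, the estimates \eqref{holder}, \eqref{chain} and \eqref{inter} bound the error in the $j$th equation by $C\e^{\nu d_j}$. Now apply \eqref{stab} to the subchain with $\omega_j=\e^{\nu d_j}$.
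\end{proof}

For this solution, define the energy and the forces by
$$W(\bz)=\frac{p-1}{2(p+1)}\int Ku^{p+1}=\sum_je_j,\qquad e_j=\frac{p-1}{2(p+1)}\int K\Theta uU_j^p,\qquad f_j=-D_jW.$$
Write \eqref{proj} as $u=IY$. By the constraints in \eqref{system},
$$W=\frac12\int uY-\frac1{p+1}\int Ku^{p+1}.$$
Let a dot denote any derivative with respect to $\bz$. The symmetry of $I$ gives $\int\dot uY=\int u\dot Y$, so $\dot W=\sum_jc_j\cdot\int\dot uU_j^p\zeta_j$. Differentiating the constraints, we get
\begin{equation}\label{force}
f_j=\sum_{s=1}^{n+1}c_{j,s}\int u\,D_j(U_j^p\zeta_{j,s})=-\big(b_jm_1\mathrm{Id}+O(\e^\nu)\big)c_j.
\end{equation}
For the last equality we replaced $u$ by $b_jU_j$ and differentiated the identity $\int U_jU_j^p\zeta_j=0$.

These formulas and Lemma \ref{solve} show that the derivatives of $(f_j,e_j)$ of each order are bounded uniformly. Moreover,
\begin{equation}\label{local}
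|D_i(f_j,e_j)|\le C\e^{\nu|i-j|},\qquad|(f_j,e_j)-(f_j',e_j')|\le C\e^{\nu d_j}.
\end{equation}
Indeed, we have
\begin{align*}
|D_iu|+|D_i(\Theta u)|&\le C\Big(U_i+\sum_lU_l\|D_iX_l\|\Big),\\
|u-u'|+|K\Theta u-\Theta'u'|&\le C\Big(|\kappa|V+\sum_{l\notin J}U_l+\sum_{l\in J}U_l\|X_l-X'_l\|\Big).
\end{align*}
Integrate against $U_j^p$ and use \eqref{inter}. For the term with $\kappa$, H\"older's inequality gives $\int|\kappa|VU_j^p\le C(\int|\kappa|\,d\mu_j)^{\theta/(1+\theta)}$.

\medskip
\noindent{\it Step 3. Expanding the forces and the energy.} Let $c_0=\int U^p$ and
$$G(z)=\frac{b_1^{p+1}}{p+1}\int(K-k)\,d\mu_z,\qquad E_j=c_0b_jb_{j+1}\lambda_j^\gamma U_{j+1}(a_j),\qquad E_0=E_N=0.$$
The functions $G(z_1)$ and $E_j$ are $O(\e)$, together with all their derivatives. Define $r_j=(r_j^f,r_j^e)$ by
\begin{equation}\label{expand}
\begin{aligned}
f_j&=D_j\big(G(z_1)+E_{j-1}+E_j\big)+r_j^f,\\
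e_j&=\frac{p-1}{2(p+1)}b_j^2m_0-\mathbf 1_{\{j=1\}}G(z_1)-\frac12(E_{j-1}+E_j)+r_j^e.
\end{aligned}
\end{equation}

\begin{lemma}\label{remainder}
We have
\begin{gather*}
|r_j|\le C\e^{1+\nu},\qquad|r_j-r_j'|\le C\e^{1+\nu}e^{-5d_j},\\
|D_ir_j|\le C\e^{1+\nu}e^{-5|i-j|},\qquad|D_lD_ir_j|\le C\e^{1+\nu}e^{-5\max\{|i-j|,|l-j|\}}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix $j$ and write $b=b_j$, $\mu=\mu_j$ and $\psi=\varphi_j-b$. Put
$$\tilde w=\sum_{i\ne j}\varphi_iU_i/U_j,\qquad\bar w=\sum_{i\ne j}b_iU_i/U_j,$$
so that $|\tilde w-\bar w|\le C\e^\nu w_j$. Then
$$\Theta=\frac{(b+\psi+\tilde w)^p}{1+\sum_{i\ne j}(U_i/U_j)^p}.$$
We use Taylor's formula where $w_j\le1$, and the boundedness of $\Theta$ elsewhere. This gives
$$K\Theta=b+p\psi+g+\mathcal E,\qquad g=b^p(K-k_j)+p\bar w,$$
where
$$|\mathcal E|\le C\Big(\e^\nu(|K-k_j|+|\psi|+w_j)+w_j^{1+\theta}+|K-k_j|w_j\Big).$$
If $h$ is bounded and $\int|h|\,d\mu\le C\e$, then H\"older's inequality and \eqref{inter} give
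\begin{equation}\label{prod}
\int|h|w_j\,d\mu\le C\e^{1+\nu}.
\end{equation}
Hence $\|\mathcal E\|_{L^1(\mu)}\le C\e^{1+\nu}+C\e^\nu\|\psi\|_{L^1(\mu)}$. The $j$th equation of \eqref{system} reads
$$\mathcal L_j(\psi,c_j)=\Big(A_j(g+\mathcal E),\ -\int\tilde w\zeta_j\,d\mu\Big).$$
Inverting $\mathcal L_j$ on $L^1(\mu)\times\R^{n+1}$, we obtain
$$\|\psi\|_{L^1(\mu)}+|c_j|\le C\e,\qquad\|\mathcal E\|_{L^1(\mu)}\le C\e^{1+\nu}.$$
Testing the first component with $\zeta_j$ and with $1$ now gives
\begin{equation}\label{tests}
m_1c_j=-\int g\zeta_j\,d\mu+O(\e^{1+\nu}),\qquad(p-1)\int\psi\,d\mu=-\int g\,d\mu+O(\e^{1+\nu}).
\end{equation}

Let
$$G_j=\frac{b^{p+1}}{p+1}\int(K-k_j)\,d\mu,\qquad\Sigma_j=b\int\bar w\,d\mu=\sum_{i\ne j}b_ib_j\int U_iU_j^p.$$
Then $b\int g\zeta_j\,d\mu=D_j(G_j+\Sigma_j)$, so \eqref{force} and \eqref{tests} yield
$$f_j=D_j(G_j+\Sigma_j)+O(\e^{1+\nu}).$$
The function $\chi=K\Theta-b$ is bounded, $\int|\chi|\,d\mu\le C\e$, and $\int\chi\,d\mu=\int\psi\,d\mu$. By \eqref{prod} and \eqref{tests},
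\begin{align*}
\int K\Theta uU_j^p&=\int(b+\chi)(b+\psi+\tilde w)\,d\mu=b^2m_0+2b\int\psi\,d\mu+\Sigma_j+O(\e^{1+\nu})\\
&=b^2m_0-\frac{2(p+1)}{p-1}\Big(G_j+\frac12\Sigma_j\Big)+O(\e^{1+\nu}).
\end{align*}

Here $G_1=G(z_1)$. The terms $G_j$ with $j\ge2$, and the terms of $\Sigma_j$ with $|i-j|\ge2$, are $O(\e^{1+\nu})$ together with their derivatives. For neighbours,
$$\int U_{j+1}^pU_j=\int U_j^pU_{j+1}=\lambda_j^\gamma\int U(y)^pU_{j+1}(a_j+\lambda_jy)\,dy=c_0\lambda_j^\gamma U_{j+1}(a_j)+O(\e^{1+\nu}).$$
The last equality holds because $U^p\le C(1+|y|)^{-n-2\sigma}$ and
$$|U_{j+1}(a_j+\lambda_jy)-U_{j+1}(a_j)|\le C\lambda_{j+1}^{-\gamma}\min\{1,e^{-L}|y|\}.$$
By \eqref{interp} with $s$ large, this expansion may be differentiated, at the cost of decreasing $\nu$. We have proved that $|r_j|\le C\e^{1+\nu}$.

All derivatives of $r_j$ are bounded. So \eqref{interp}, with $s$ large, gives $|D_ir_j|\le C\e^{1+\nu}$. The explicit terms in \eqref{expand} involve only $z_{j-1},z_j,z_{j+1}$. Therefore \eqref{local} gives $|D_ir_j|\le C\e^{\nu|i-j|}$ if $|i-j|\ge2$, and $|r_j-r'_j|\le C\e^{\nu d_j}$ if $d_j\ge2$.

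A weighted geometric mean of $\e^{1+\nu}$ and $\e^{\nu d}$ is at most $\e^{1+\nu'}e^{-10d}$, for some $\nu'>0$ and all small $\e$. This proves the second and third estimates, with $10$ in place of $5$. The last estimate follows by applying \eqref{interp} to $D_ir_j$, since $D_l$ and $D_i$ commute for $l\ne i$.
\end{proof}

\medskip
\noindent{\it Step 4. Balancing the bubbles after the first.} Let $b_*=b_1^{p+1}/(p+1)$, so that $G=b_*\bar K+\text{const}$. Define $\beta_*>0$ by $e^{\beta_*}=1+6\Lambda^2$, and set
$$\Psi(t)=\frac{b_*\e}{2\Lambda}\big(1-e^{-\beta_*(t-t_*)}\big),\qquad T(t)=\Psi'(t).$$
Define the spacing $\ell(t)$ by
$$\gamma c_0e^{-\gamma\ell(t)}=T(t).$$
Then $\ell$ is affine, with slope independent of $\e$. For $|t-t_*|\le2$ we have $\ell(t)=L+O(1)$, and $T(t)$ is comparable to $\e$.

Fix $N\ge3$. From now on our chains have $2N$ bubbles. Let $z=(a,t)$ be a point of $S$, or be obtained from one by moving for time at most one along a component of $D$. Define the uniform chain $\bar\bz(z)$ by
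$$\bar z_j=(a,\bar t_j),\qquad\bar t_j=t+\gamma^{-1}\log b_1+(j-1)\ell(t),\qquad1\le j\le2N.$$
Bars will denote the objects of the constant problem for $\bar\bz(z)$.

Let $\delta=(\delta_j)_{2\le j\le N}$, where $\delta_j=(y_j,\tau_{j-1})\in\R^n\times\R$ and $|\delta_j|\le1$. Put $y_1=0$, $y_j=0$ for $j>N$, and $\tau_j=0$ for $j\ge N$. Define $\bz(z,\delta)$ by
$$t_1=t+\tau_1,\qquad t_j=\bar t_j+\tau_j\quad(j\ge2),\qquad a_j=a+\lambda_jy_j.$$
For small $\e$ we have $t_j-t_*\ge(1-\nu_0)(j-1)L$ when $j\ge2$. So (H2), (H3) and \eqref{harnack} show that $\bz(z,\delta)$ is a chain, with $M$ independent of $\e$ and $N$. For this chain,
\begin{equation}\label{Ej}
E_j=\frac T\gamma e^{-\gamma(\tau_{j+1}-\tau_j)}\,U\Big(y_{j+1}-\frac{\lambda_j}{\lambda_{j+1}}y_j\Big),\qquad\bar E_j=\frac T\gamma\qquad(1\le j<2N).
\end{equation}
We use the norms $\|\delta\|_s=\max_je^{sj}|\delta_j|$ with $s=1$ and $s=4$.

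\begin{lemma}\label{toda}
There is a smooth function $\delta(z)$ on a neighbourhood of $S$ such that the chain $\bz(z,\delta(z))$ satisfies $f_j=0$ for $2\le j\le N$. On $S$,
$$\|\delta(z)\|_4+\|D\delta(z)\|_1\le C\e^\nu.$$
Moreover, $|\bar f_j|\le C\e^{1+\nu}e^{-5j}$ for $2\le j\le N$.
\end{lemma}

\begin{proof}
Let $\mathcal G_j(z,\delta)=f_j(\bz(z,\delta))/T(t)$ for $2\le j\le N$.

First take $\delta=0$. Fix $j$, and consider the constant problem for the subchain $J=\{2,\dots,2j-2\}$. It is invariant under the reflection $x\mapsto2a-x$ and under the Kelvin transform in the sphere $|x-a|=\lambda_j$. The reflection reverses the horizontal components of $\zeta_j$, and the Kelvin transform reverses the vertical one. By uniqueness, $c_j'=0$, and hence $f_j'=0$. The explicit terms for $f_j$ and $f_j'$ in \eqref{expand} vanish, by \eqref{Ej}. Since $d_j=j-1$, Lemma \ref{remainder} gives
\begin{equation}\label{G0}
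|\mathcal G_j(z,0)|\le C\e^\nu e^{-5j}.
\end{equation}
The same argument proves the estimate for $\bar f_j$.

Next define
$$(\mathcal T\delta)_j=\big(-2y_j,\ -\gamma(\tau_{j-1}-2\tau_j+\tau_{j+1})\big),\qquad2\le j\le N.$$
The equations $\tau_{j-1}-2\tau_j+\tau_{j+1}=h_j$, with $\tau_N=\tau_{N+1}=0$, have the unique solution
$$\tau_{j-1}=\sum_{i=j}^N(i-j+1)h_i.$$
So $\mathcal T^{-1}$ is bounded in both norms, uniformly in $N$. By \eqref{expand}, \eqref{Ej} and Lemma \ref{remainder},
$$\|\partial_\delta\mathcal G-\mathcal T\|\le C(\e^\nu+\|\delta\|_4)$$
in both operator norms. The contraction principle and \eqref{G0} give a unique solution of $\mathcal G(z,\delta)=0$ in a small fixed ball, and $\|\delta(z)\|_4\le C\e^\nu$. It is smooth by the implicit function theorem.

It remains to estimate $D\delta$. Fix $\delta$ with $\|\delta\|_4\le C\e^\nu$, and move $z\in S$ for time at most one along a component of $D$. Along this path $|\mathcal G_j|\le C\e^\nu e^{-4j}$. In the frame $D_i$, the velocity of $z_i$ is $O(i)$ and its derivative is $O(i^2)$. By \eqref{expand} and Lemma \ref{remainder}, the second derivative of $\mathcal G_j$ along the path is at most $Cj^2$. So \eqref{interp} with $s=2$ gives
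$$|D\mathcal G_j|\le Cj\e^{\nu/2}e^{-2j}\le C\e^{\nu/2}e^{-j}.$$
The estimate follows from $D\delta=-(\partial_\delta\mathcal G)^{-1}D\mathcal G$.
\end{proof}

\medskip
\noindent{\it Step 5. Balancing the first bubble.} In this step $W,f_j,e_j$ are evaluated at $\bz(z,\delta(z))$, for $z\in S$. We first compare this chain with $\bar\bz(z)$.

By \eqref{expand} and Lemmas \ref{remainder} and \ref{toda}, replacing $\delta(z)$ by $0$ changes $(f_j,e_j)$ by at most $C\e^{1+\nu}e^{-4j}$. The chains $\bz(z,0)$ and $\bar\bz(z)$ have the common subchain $J=\{2,\dots,2N\}$, and they have the same $E_j$. Applying Lemma \ref{remainder} to both, we obtain
\begin{equation}\label{close}
|f_j-\bar f_j|+|e_j-\bar e_j|\le C\e^{1+\nu}e^{-4j}\qquad(2\le j\le2N).
\end{equation}
For $j=1$, \eqref{expand} gives $\bar e_1-e_1=\text{const}+G(z)+O(\e^{1+\nu})$. Summing over $j$, we find
\begin{equation}\label{energy}
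\bar W-W=\text{const}+G(z)+O(\e^{1+\nu}),
\end{equation}
uniformly in $N$. The constant does not depend on $z$.

Now let $\partial$ be a component of $D$ acting on $z$. Let $v_j$ and $\bar v_j$ be the resulting velocities of $z_j$ and $\bar z_j$, in their frames. Then
$$\partial(\bar W-W)=\sum_{j=1}^{2N}f_j\cdot v_j-\sum_{j=1}^{2N}\bar f_j\cdot\bar v_j.$$
We have $f_j=0$ for $2\le j\le N$. For $j>N$ we have $v_j=\bar v_j=O(j)$, so by \eqref{close} these indices contribute $O(e^{-N})$.

By the reflection and translation invariance of the constant problem, $\bar f_j$ is vertical and depends only on $t$. Denote its vertical component by $\bar f_j^{\,\mathrm v}$. Then
$$\sum_{j=1}^N\bar f_j\cdot\bar v_j=h(t)\,\partial t,\qquad h(t)=\sum_{j=1}^N\big(1+(j-1)\ell'\big)\bar f_j^{\,\mathrm v}.$$
By \eqref{expand}, $\bar f_1^{\,\mathrm v}=\gamma\bar E_1+O(\e^{1+\nu})$. Together with Lemma \ref{toda}, this gives $h(t)=T(t)+O(\e^{1+\nu})$. The function
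$$\Phi(z)=\bar W-W+\int_{t_*}^th(s)\,ds$$
therefore satisfies
\begin{equation}\label{Phi}
\partial\Phi=f_1\cdot v_1+O(e^{-N}),\qquad\Phi(z)=\text{const}+b_*\bar K(z)+\Psi(t)+O(\e^{1+\nu}).
\end{equation}

We claim that $\Phi$ attains its maximum over $S$ at an interior point. By (H1), $S$ is compact, and at each boundary point either $\bar K(z)=\bar K(z_*)-\e/\Lambda$ or $t=t_*-1$. In the first case we use $\Psi<b_*\e/(2\Lambda)$. In the second case, $\bar K(z)\le\bar K(z_*)+2\Lambda\e$ by (H2), while $\Psi(t_*-1)=-3b_*\Lambda\e$. Since $\Psi(t_*)=0$, both cases give
$$b_*\bar K(z)+\Psi(t)\le b_*\bar K(z_*)+\Psi(t_*)-\frac{b_*\e}{2\Lambda}\qquad\text{on }\partial S.$$
For small $\e$, independently of $N$, the claim follows from \eqref{Phi}.

Let $z^N$ be a maximum point. Since $z_1=(a,t+\tau_1(z))$, Lemma \ref{toda} shows that the $n+1$ velocities $v_1$ form a matrix $\mathrm{Id}+O(\e^\nu)$. So \eqref{Phi} gives $|f_1|\le Ce^{-N}$ at $z^N$. By \eqref{force}, the multipliers of the chain $\bz(z^N,\delta(z^N))$ satisfy
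\begin{equation}\label{mult}
|c_1|\le Ce^{-N},\qquad c_j=0\quad(2\le j\le N),\qquad|c_j|\le C\quad(N<j\le2N).
\end{equation}

\medskip
\noindent{\it Step 6. Passing to the limit.} Fix $\e$, and let $u_N$ be the function given by Lemma \ref{solve} for this chain. It is comparable to $\sum_{j\le2N}U_j$. By \eqref{proj} and \eqref{mult},
\begin{equation}\label{almost}
|u_N-I(Ku_N^p)|\le Ce^{-N}U_1+C\sum_{j=N+1}^{2N}U_j.
\end{equation}
The right-hand side tends to zero uniformly as $N\to\infty$, because $U_j\le\lambda_j^{-\gamma}$.

The points $z^N$ lie in the compact set $S$. So \eqref{cyl} gives a constant $C_\e$, independent of $N$, such that
$$u_N\le C_\e(1+|x|)^{-\gamma}\quad\text{in }\R^n,\qquad u_N\ge C_\e^{-1}(1+|x|)^{-\gamma}\quad\text{for }|x|\le\lambda_N.$$
As $2\gamma+\gamma p=n+\gamma>n$, the functions $I(Ku_N^p)$ are locally bounded and locally equicontinuous. Along a subsequence, each $z_j$ converges, and $u_N$ converges locally uniformly to a continuous function $u$. Dominated convergence in \eqref{almost} shows that $u$ solves \eqref{eq}. The two bounds above give \eqref{slow}.

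Finally, evaluating \eqref{cyl} at $|x-a|=\sqrt{\lambda_j\lambda_{j+1}}$ gives
$$0<\liminf_{|x|\to\infty}|x|^\gamma u(x)\le C\e^{1/2},$$
with $C$ independent of $\e$. By Lemma \ref{select}, $\e$ can be taken arbitrarily small. Hence there are infinitely many distinct solutions, and Theorem \ref{T3} is proved. \hfill$\square$

\end{document}
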